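\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ssection}[1]{\section[#1]{\centering\normalfont\scshape #1}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{\bf The Cost of Low Storage in Runge--Kutta Methods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that limiting the storage of a Runge--Kutta (RK) method changes the rate at which its number of stages must grow with its order. Every explicit or diagonally implicit method of order $p$ that can be run in $r$ registers has at least $p^{\varphi}/(600\,r^{\varphi-1})$ stages, where $\varphi=1.618\ldots$ is the golden ratio. The bound covers all of the usual low-storage formats. Its proof is recursive: a short method of high order contains many accurate stages, and with little storage these must be produced by many disjoint blocks of stages, each of high order itself. For comparison, we construct explicit methods with $O(p^{3/2})$ stages when storage is unrestricted. Hence a fixed number of registers, or even $p^{0.19}$ of them, costs a factor in stages that grows as a power of $p$. The exact exponent for fixed $r\ge3$ remains open; it lies between $\varphi$ and $2$.
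\end{abstract}

\ssection{INTRODUCTION}

One of the first RK methods designed for an electronic computer was designed around its memory. Gill (1951) selected, among the four-stage methods of order four, one that could be carried out with three storage locations per unknown.

The same concern arises today in fluid dynamics, acoustics and other fields in which a partial differential equation is reduced to a very large system $y'=f(y)$. A single copy of $y$ may fill a good part of the machine, and so the methods in use overwrite a few vectors again and again (Kennedy, et al.\ (2000), Ketcheson (2010)). This removes free coefficients, and designers make up for the loss by adding stages. At low orders a few extra stages are enough. It is natural to ask whether this remains so: can low-storage methods reach every order with at most a constant times the number of stages that general methods need?

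An RK method with $s$ \emph{stages} is given by a real $s\times s$ matrix $A=(a_{jk})$ and a vector $b\in\R^s$. It approximates the solution of $y'=f(y)$, $y(0)=y_0$, at time $h$ by
\[
y_1=y_0+h\sum_{j=1}^s b_jF_j,\qquad\text{where}\qquad F_j=f\Big(y_0+h\sum_{k=1}^s a_{jk}F_k\Big).
\]
It has \emph{order} $p$ if $y_1-y(h)=O(h^{p+1})$ for every smooth $f$ in every dimension. It is \emph{explicit} if $A$ is strictly lower triangular, and \emph{diagonally implicit} if $A$ is lower triangular. Its \emph{abscissae} are the entries of $c=A\one$. We call the memory for one vector of the size of $y$ a \emph{register}. We set out to:
\begin{enumerate}
\item Summarize what is known about stages, order and storage;
\item Give a measure of storage that does not depend on a particular format;
\item Bound the number of stages from below in terms of order and storage;
\item Bound it from above when storage is unrestricted;
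\item Compare the two bounds, and so answer the question above in the negative.
\end{enumerate}

\ssection{PAST WORK}

Work on low storage has proceeded mostly by choosing a recurrence and solving the order conditions within it. The main families are the following.
\begin{enumerate}
\item Williamson (1980) updates one increment and one approximate solution at each stage. Carpenter and Kennedy (1994) obtained order four in this two-register format with five stages. Blanes and Escorihuela-Tom\`as (2026) derive two-register methods from splitting methods.
\item In the format of van der Houwen (1972), $a_{jk}=b_k$ except near the diagonal. Kennedy, et al.\ (2000) developed versions with two or more registers.
\item Ketcheson (2010) allows more general linear updates of two or three registers.
\end{enumerate}

The lower bounds that apply to all of these families are the ones for explicit methods in general. Butcher (1965, 1985) showed that $s\ge p+1$ for $p\ge5$, that $s\ge p+2$ for $p\ge7$, and that $s\ge p+3$ for $p\ge8$, and Butcher (1975) showed that $s-p$ must be unbounded. None of these bounds is superlinear in $p$, and none involves storage. We know of no published bound, valid for all orders, that depends on the number of registers.

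The published families of arbitrary order have a quadratic number of stages. Extrapolation of Euler's method runs $1,2,\ldots,p$ equal substeps from $y_0$ and combines the results linearly. It takes at most $p(p+1)/2$ stages and three registers, which hold $y_0$, the current value and the running sum. Extrapolation of the midpoint rule (Gragg (1965)) takes about $p^2/4$ stages and also a bounded number of registers. He and Huang (2026) construct methods with no limit on storage, and their count is again asymptotic to $p^2/4$. So these constructions show no asymptotic advantage of large storage.

\ssection{APPROACH AND CRITERIA}

We will study a set of consecutive stages as though it were a method in its own right. For this we need a criterion for low storage, a form of the order conditions in which they can be multiplied, and a notion of order for such a set. In this section and the next, $A$ is lower triangular.

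\subsection{A Measure of Storage}

We say that a method \emph{runs in $r$ registers} if it can be arranged as follows. After stage $i$, only $r$ vectors are kept, each a fixed linear combination of $y_0,hF_1,\ldots,hF_i$. Every later argument of $f$, and the output, is a fixed linear combination of these vectors and of the $hF_k$ with $k>i$. We do not charge for work space used within a stage.

\begin{definition}
The storage rank of a method is the largest rank of the submatrices $(a_{jk})_{j>i,\;k\le i}$, $1\le i<s$. It is $0$ if $s=1$.
\end{definition}

\begin{proposition}\label{prop:rank}
A method that runs in $r$ registers has storage rank at most $r$.
\end{proposition}

\begin{proof}
For each vector kept after stage $i$, list its coefficients on $hF_1,\ldots,hF_i$. For every $j>i$, the row $(a_{j1},\ldots,a_{ji})$ is a linear combination of these $r$ lists.
\end{proof}

All of the formats in Section 2 run in a bounded number of registers in this sense. From here on, the lower bound uses only the storage rank.

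\subsection{Order of a Method and of a Stage}

Consider pairs $(x,g)$, where $x\in\R^s$ and $g$ is a real polynomial in $t$. We add and multiply pairs componentwise, with vectors multiplied entry by entry. Put
\[
T(x,g)=\Big(Ax,\ \int_0^t g(\tau)\,d\tau\Big).
\]
To each rooted tree $\theta$ we attach a pair $w(\theta)$. The tree with one vertex has $w(\theta)=(\one,1)$. If deleting the root of $\theta$ leaves the trees $\theta_1,\ldots,\theta_l$, then $w(\theta)=\prod_i Tw(\theta_i)$. Let $W_u$ be the linear span of the $w(\theta)$ over all trees with at most $u$ edges. Merging two roots, or adding a new root, shows that
\begin{equation}\label{eq:grade}
W_uW_v\subseteq W_{u+v},\qquad TW_u\subseteq W_{u+1}.
\end{equation}
If $(x,g)\in W_u$ then $\deg g\le u$. Also $(c,t)=T(\one,1)\in W_1$, so $(g(c),g)\in W_u$ for every polynomial $g$ of degree at most $u$.

The one outside result that we use is the theorem of Butcher (1963) on order conditions; see Hairer, et al.\ (1993, Section II.2). In our notation it states that a method has order $p$ if and only if
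\begin{equation}\label{eq:order}
b^{T}x=\int_0^1 g(t)\,dt\qquad\text{for all }(x,g)\in W_{p-1}.
\end{equation}

\begin{definition}
Stage $j$ is $u$-accurate if $x_j=g(c_j)$ for all $(x,g)\in W_u$.
\end{definition}

One element of $W_u$ detects all of the stages that fail to be $u$-accurate.

\begin{proposition}\label{prop:detect}
For every $u\ge1$ there is $z\in\R^s$ such that $(z,0)\in W_u$, and $z_j=0$ exactly when stage $j$ is $u$-accurate.
\end{proposition}

\begin{proof}
The vectors $x-g(c)$, for $(x,g)\in W_u$, form a linear space $E$. Each $z\in E$ has $(z,0)\in W_u$, because $(g(c),g)\in W_u$. Stage $j$ is $u$-accurate exactly when the $j$th coordinate vanishes on all of $E$. A real vector space is not a finite union of proper subspaces, so some $z\in E$ is nonzero in every other coordinate.
\end{proof}

\subsection{Order of a Block}

A \emph{block} is a nonempty set of consecutive stages. Fix an integer $r\ge0$.

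\begin{definition}\label{def:carry}
A block $I$ carries order $p$ if there are a vector $\ell\in\R^s$ that is zero outside $I$, distinct nonzero reals $\gamma_1,\ldots,\gamma_l$ with $l\le r+1$, and reals $\alpha_1,\ldots,\alpha_l$, not all zero, such that
\[
\ell^{T}x=\sum_{i=1}^l\alpha_i\int_0^{\gamma_i}g(t)\,dt\qquad\text{for all }(x,g)\in W_{p-1}.
\]
\end{definition}

The spaces $W_u$ here are always those of the whole method. By (\ref{eq:order}), the block of all stages of a method of order $p$ carries order $p$. The next fact adapts the classical argument, by squaring, that limits the degree of a quadrature rule.

\begin{proposition}\label{prop:square}
Suppose that $I$ carries order $p$. If $(x,g)\in W_d$, where $x$ vanishes on $I$ and $g\ne0$, then $p\le 2d+r$. In particular, $p\le 2|I|+r$.
\end{proposition}

\begin{proof}
The right side in Definition~\ref{def:carry} equals $\int_\R \rho g$ for a step function $\rho$ of bounded support, whose jumps lie among $0,\gamma_1,\ldots,\gamma_l$. The jump at $\gamma_i$ has size $|\alpha_i|$, so $\rho\ne0$. The support of $\rho$ is covered by at most $r+1$ intervals on each of which $\rho$ is constant, so $\rho$ changes sign at most $r$ times. Hence there is a nonzero polynomial $\sigma$ of degree at most $r$ with $\rho\sigma\ge0$.

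Multiply $(x,g)$ by $(\sigma(c)g(c),\sigma g)\in W_{d+r}$. The product lies in $W_{2d+r}$, its vector part vanishes on $I$, and its polynomial part is $\sigma g^2$. If $2d+r\le p-1$, Definition~\ref{def:carry} would give $0=\int\rho\sigma g^2>0$.

For the last statement, take $g(t)=\prod_{j\in I}(t-c_j)$ and $x=g(c)$.
\end{proof}

\ssection{RESULTS: METHODS WITH RESTRICTED STORAGE}

We first show that a short block of high order contains accurate stages at many different abscissae. We then show that low storage turns those stages into many disjoint blocks, to which the same reasoning applies again.

\subsection{Short Blocks Have Many Accurate Stages}

The proof below finds a plane curve through a finite set by counting coefficients, and then divides out a line. Related arguments are used to bound the Waring rank of a form (Ranestad and Schreyer (2011), Carlini, et al.\ (2012)).

\begin{proposition}\label{prop:curve}
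Let $I$ be a block of $n$ stages that carries order $p$, and let $u\ge1$. If the $u$-accurate stages of $I$ have $\nu$ distinct abscissae, then
\[
p\le 2\nu+4\sqrt{nu}+r .
\]
\end{proposition}

\begin{proof}
Take $z$ from Proposition~\ref{prop:detect}, and put $D_1=\lfloor\sqrt{nu}\rfloor$ and $D_2=\lfloor\sqrt{n/u}\rfloor$. Then $(D_1+1)(D_2+1)>n$. So there is a nonzero polynomial $P(X,Y)$, of degree at most $D_1$ in $X$ and at most $D_2$ in $Y$, with $P(c_j,z_j)=0$ for all $j\in I$.

Write $P=Y^eP_0$, where $P_0(X,0)$ is not the zero polynomial. If $j\in I$ is not $u$-accurate then $z_j\ne0$, and so $P_0(c_j,z_j)=0$. Let $N$ be the monic polynomial of degree $\nu$ that vanishes at the abscissae of the $u$-accurate stages of $I$.

Now substitute the pairs $(c,t)\in W_1$ and $(z,0)\in W_u$ for $X$ and $Y$ in $N(X)P_0(X,Y)$. By (\ref{eq:grade}),
\[
\big(N(c)P_0(c,z),\ N(t)P_0(t,0)\big)\in W_d,\qquad d=\nu+D_1+uD_2\le\nu+2\sqrt{nu}.
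\]
The vector part vanishes on all of $I$, and the polynomial part is nonzero. Proposition~\ref{prop:square} gives the result.
\end{proof}

\subsection{Accurate Stages Give Disjoint Blocks}

This is the only step in which storage enters.

\begin{proposition}\label{prop:blocks}
Suppose that the storage rank is at most $r$, and let $u\ge1$. If the $u$-accurate stages of a block $I$ have $\nu\ge1$ distinct abscissae, then $I$ contains $\lfloor(\nu-1)/(r+1)\rfloor$ disjoint blocks, each of which has more than $r$ stages and carries order $u$.
\end{proposition}

\begin{proof}
At least $\nu-1$ of the abscissae are nonzero. For each of these choose one $u$-accurate stage of $I$. List the chosen stages in increasing order and cut the list into groups of $r+1$, discarding any remainder. For a group $j_1<\cdots<j_{r+1}$, let $J$ be the block of all stages from $j_1$ to $j_{r+1}$. These blocks are disjoint and lie in $I$.

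Restrict the rows $j_1,\ldots,j_{r+1}$ of $A$ to the columns $k<j_1$. They belong to a matrix of rank at most $r$, or are empty if $j_1=1$. So there are $\alpha_1,\ldots,\alpha_{r+1}$, not all zero, for which the vector with entries $\ell_k=\sum_i\alpha_ia_{j_ik}$ vanishes for $k<j_1$. It also vanishes for $k>j_{r+1}$, because $A$ is lower triangular. Thus $\ell$ is zero outside $J$.

If $(x,g)\in W_{u-1}$ then $T(x,g)\in W_u$. Since each $j_i$ is $u$-accurate,
\[
\ell^Tx=\sum_i\alpha_i(Ax)_{j_i}=\sum_i\alpha_i\int_0^{c_{j_i}}g(t)\,dt .
\]
The $c_{j_i}$ are distinct and nonzero, so $J$ carries order $u$.
\end{proof}

\subsection{The Lower Bound}

Let $\varphi=(1+\sqrt5)/2$. We will use the identity $(2-\varphi)\varphi=\varphi-1$.

\begin{theorem}\label{thm:lower}
Let $r\ge1$. An explicit or diagonally implicit RK method of order $p$ with storage rank at most $r$ has
\[
s\ \ge\ \frac{p^{\varphi}}{600\,r^{\varphi-1}}
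\]
stages. In particular, this holds for every such method that runs in $r$ registers.
\end{theorem}

\begin{proof}
The storage rank is at most $s$, and lowering $r$ only strengthens the bound, so we may assume that $r\le s$. It is then enough to prove the following claim, which we do by induction on $p\ge1$, with the method and $r$ fixed:
\begin{quote}
If a block of $n\ge r$ stages carries order $p$, then $n\ge (r/600)(p/r)^{\varphi}$.
\end{quote}
Put $\xi=p/r$, so that the claimed bound is $p\,\xi^{\varphi-1}/600$. By Proposition~\ref{prop:square} we have $p\le2n+r\le3n$. This proves the claim if $\xi^{\varphi-1}\le200$, which includes the case $p=1$.

Now let $\xi^{\varphi-1}>200$, so that $\xi>200$, and suppose for a contradiction that
\begin{equation}\label{eq:small}
n<\frac{p\,\xi^{\varphi-1}}{600}.
\end{equation}
Put $u=\lfloor p^2/(64n)\rfloor$. Since $n\ge p/3$, we have $u<p$. By (\ref{eq:small}),
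\[
\frac{p^2}{64n}>\frac{600}{64}\,r\,\xi^{2-\varphi}>1 .
\]
So $u\ge1$, and rounding down loses a factor of at most $2$:
\begin{equation}\label{eq:u}
\frac ur\ \ge\ \frac{600}{128}\,\xi^{2-\varphi}.
\end{equation}

Our choice of $u$ gives $4\sqrt{nu}\le p/2$. By Proposition~\ref{prop:curve}, the $u$-accurate stages of the block have $\nu\ge p/4-r/2$ distinct abscissae. The number of disjoint blocks supplied by Proposition~\ref{prop:blocks} is therefore at least
\[
\frac{\nu-1-r}{r+1}\ \ge\ \frac{p/4-5r/2}{2r}\ =\ \frac{\xi}{8}-\frac54\ \ge\ \frac{\xi}{10}.
\]
Each has more than $r$ stages and carries order $u<p$, so the induction hypothesis applies to it. Adding their sizes and using (\ref{eq:u}),
\[
n\ \ge\ \frac{\xi}{10}\cdot\frac r{600}\Big(\frac{600}{128}\Big)^{\varphi}\xi^{(2-\varphi)\varphi}
\ =\ \frac1{10}\Big(\frac{600}{128}\Big)^{\varphi}\cdot\frac{p\,\xi^{\varphi-1}}{600}.
\]
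Because $(600/128)^{\varphi}>(600/128)^{3/2}>10$, this contradicts (\ref{eq:small}). The last statement of the theorem follows from Proposition~\ref{prop:rank}.
\end{proof}

\ssection{RESULTS: METHODS WITH UNRESTRICTED STORAGE}

To conclude that Theorem~\ref{thm:lower} reflects a cost of storage, we need general methods with far fewer than $p^{\varphi}$ stages. The families of Section 2 are quadratic, so we prove a suitable bound here. The outer iteration is defect correction (Stetter (1978)), with a linearized error equation as in Newton's method for power series (Brent and Kung (1978)). We solve that equation at many points at once, by a lifting of Hensel type.

Let $p\ge2$ and $m=\lceil\sqrt p\,\rceil$. We build the method one stage at a time. Call a vector \emph{available} if it is a linear combination of the $hF_j$ computed so far, with rational coefficients that do not depend on $f$, $y_0$ or $h$. If $v$ is available, then one more explicit stage makes $hf(y_0+v)$ available. A vector polynomial in $t$ is available if its coefficients are. Rational linear operations on available data, such as interpolation at rational points, integration, and division by a rational polynomial, cost no stages.

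All $O(\cdot)$ terms refer to $h\to0$ with $f$, $y_0$ and $p$ fixed, and apply to polynomials coefficient by coefficient. Put
\[
Z_*(t)=\sum_{k=1}^p y^{(k)}(0)\frac{(ht)^k}{k!}.
\]
For each fixed $t$,
\begin{equation}\label{eq:taylor}
y_0+Z_*(t)=y(ht)+O(h^{p+1}),\qquad hf(y_0+Z_*(t))=Z_*'(t)+O(h^{p+1}).
\end{equation}
An \emph{approximation of level $q$} is an available polynomial $Z$ of degree at most $p$ with $Z(0)=0$ and $Z-Z_*=O(h^q)$. Level $p+1$ gives a method of order $p$, with output $y_0+Z(1)$.

The polynomial $Z=0$ has level $1$. If $Z$ has level $q\le p$, interpolate $hf(y_0+Z(t))$ at $p$ rational points and integrate from $0$. By (\ref{eq:taylor}), the result has level $q+1$. So we reach level $m$ in $(m-1)p$ stages. After that we can gain $m$ levels at a time.

\begin{proposition}\label{prop:gain}
Let $m\le q\le p$. From an approximation of level $q$, one of level $q'=\min(q+m,\,p+1)$ can be obtained with at most $9m^2+7m$ further stages.
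\end{proposition}

\begin{proof}
Write $\equiv$ for equality up to $O(h^{q'})$, and let $\varepsilon=Z_*-Z=O(h^q)$. Let $\sum_kJ_k\tau^k$ be the Taylor expansion of the Jacobian $f'(y(\tau))$, and put $B(t)=\sum_{k<m}h^{k+1}t^kJ_k$. Since $q\ge m$, Taylor's formula gives, for each fixed $t$ and each $v=O(h^q)$,
\begin{equation}\label{eq:jac}
hf(y_0+Z(t)+v)-hf(y_0+Z(t))\equiv B(t)v .
\end{equation}

\emph{Step 1: the defect.} Taking $v=\varepsilon(t)$ in (\ref{eq:jac}) and using (\ref{eq:taylor}),
\[
hf(y_0+Z(t))-Z'(t)\equiv\varepsilon'(t)-B(t)\varepsilon(t).
\]
The right side is a polynomial of degree less than $m^2+m$. So $m^2+m$ stages and an interpolation give an available polynomial $\delta\equiv\varepsilon'-B\varepsilon$ of degree less than $m^2+m$. Note that $\delta=O(h^q)$.

\emph{Step 2: products.} Fix $6m$ rational points, and spend $6m$ stages on the values of $hf(y_0+Z(t))$ there. Let $n$ be $m$ or $3m$, and let $v=O(h^q)$ be an available polynomial of degree less than $n$. Then $Bv$ has degree less than $2n$. Applying (\ref{eq:jac}) at $2n$ of the points and interpolating, we obtain in $2n$ stages an available polynomial $[Bv]\equiv Bv$ of degree less than $2n$.

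\emph{Step 3: lifting.} Let $n$ be $m$ or $3m$, let $t_1,\ldots,t_n$ be distinct rationals, and put $Q(t)=\prod_i(t-t_i)$. Suppose that vectors $v_1,\ldots,v_n$ and a polynomial $R$ are available and are $O(h^q)$. We claim that $2nm$ stages give available polynomials $S$ and $G$, both $O(h^q)$ and of degree less than $n(m+1)$, such that
\begin{equation}\label{eq:lift}
S(t_i)=v_i\ \text{ for all } i,\qquad G\equiv BS,\qquad Q^{m-1}\text{ divides }S'-G-R .
\end{equation}
We take
\[
S=\sum_{k<m}Q^kS_k,\qquad G=\sum_{k<m}Q^k[BS_k],\qquad \deg S_k<n,
\]
and choose the $S_k$ in turn. Let $S_0$ interpolate the $v_i$. For $k\ge1$, suppose that the terms with index less than $k$ give $S'-G-R=Q^{k-1}H$ for an available polynomial $H$; this is trivially so for $k=1$. The roots of $Q$ are simple, so we may define $S_k$ by
\[
S_k(t_i)=-\frac{H(t_i)}{k\,Q'(t_i)},\qquad i=1,\ldots,n .
\]
Then $Q$ divides $H+kQ'S_k$, and adding the terms with index $k$ makes $S'-G-R$ divisible by $Q^k$. Only the $m$ products $[BS_k]$ cost stages, which proves the claim.

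\emph{Step 4: reducing the defect.} Apply Step 3 with $n=m$, $t_1=0$, all $v_i=0$ and $R=\delta$. From now on $Q$, $S$ and $G$ refer to this application. We have $\delta-S'+G=Q^{m-1}K$, where $K=O(h^q)$ is available and has degree less than $2m$. The polynomial $\eta=\varepsilon-S$ satisfies
\[
\eta(0)=0,\qquad \eta'-B\eta\equiv Q^{m-1}K .
\]
Let $U(t,\tau)$ solve $\partial_tU=B(t)U$, with $U(\tau,\tau)$ the identity matrix. Picard iteration expands $U$ in powers of $h$, and the coefficient of $h^k$ is a homogeneous polynomial of degree $k$ in $(t,\tau)$. Let $\widehat U$ be the sum of the terms with $k<m$. By variation of constants,
\[
\eta(t)\equiv\int_0^t\widehat U(t,\tau)K(\tau)\,Q(\tau)^{m-1}\,d\tau .
\]
This holds at each fixed $t$, and hence coefficient by coefficient, since both sides have bounded degree. The product $\widehat U(t,\tau)K(\tau)$ has degree less than $3m$ in $\tau$. So, if $\tau_1,\ldots,\tau_{3m}$ are distinct rationals with Lagrange polynomials $L_i$, then
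\begin{equation}\label{eq:eta}
\eta(t)\equiv\sum_{i=1}^{3m}\Omega_i(t)\,\widehat U(t,\tau_i)K(\tau_i),\qquad \Omega_i(t)=\int_0^tL_i(\tau)Q(\tau)^{m-1}\,d\tau .
\end{equation}

\emph{Step 5: the remaining terms.} Apply Step 3 again, with $n=3m$, the points $\tau_i$, the values $K(\tau_i)$ and $R=0$. Call the resulting first polynomial $\widetilde S$. Let $Y_i$ be its Taylor polynomial of degree $m-1$ at $\tau_i$, which is available. We claim that $Y_i(t)\equiv\widehat U(t,\tau_i)K(\tau_i)$.

The difference $D$ of the two sides has degree less than $m$, and $D(\tau_i)=0$. By (\ref{eq:lift}), the Taylor coefficients of $Y_i'-BY_i$ at $\tau_i$ of orders $0,\ldots,m-2$ are $\equiv0$. Since $\partial_t\widehat U-B\widehat U=O(h^m)$ and $K(\tau_i)=O(h^q)$, the same is true of $D'-BD$. Writing $D_k$ and $B_k$ for Taylor coefficients at $\tau_i$, we have
\[
D_0=0,\qquad (k+1)D_{k+1}\equiv\sum_{a=0}^kB_aD_{k-a}\quad(0\le k\le m-2).
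\]
So $D\equiv0$ by induction on $k$, as claimed.

By (\ref{eq:eta}), the available polynomial $S+\sum_i\Omega_iY_i$ is $\equiv\varepsilon$, and it vanishes at $0$. Its terms of degree above $p$ are $\equiv0$. Deleting them and adding the rest to $Z$ gives an approximation of level $q'$. The number of stages used is $(m^2+m)+6m+2m^2+6m^2=9m^2+7m$.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $p\ge2$ there is an explicit RK method of order $p$, with rational coefficients, that has at most $10m^3+6m^2$ stages, where $m=\lceil\sqrt p\,\rceil$.
\end{theorem}

\begin{proof}
Reaching level $m$ takes at most $(m-1)m^2$ stages. Since $m+m^2\ge p+1$, at most $m$ applications of Proposition~\ref{prop:gain} then reach level $p+1$. The total is at most $(m-1)m^2+m(9m^2+7m)=10m^3+6m^2$.
\end{proof}

\ssection{RESULTS: THE COST OF LOW STORAGE}

Let $s(p)$ be the least number of stages of an explicit method of order $p$. Let $s_r(p)$ be the least number among those that run in $r$ registers, with $s_r(p)=\infty$ if there are none.

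\begin{theorem}\label{thm:gap}
There is an absolute constant $\kappa>0$ such that, for all $p\ge2$ and $r\ge1$,
\[
\frac{s_r(p)}{s(p)}\ \ge\ \kappa\left(\frac{p^{\,1-\varphi/2}}{r}\right)^{\varphi-1}.
\]
\end{theorem}

\begin{proof}
Divide the bound of Theorem~\ref{thm:lower} by the bound $s(p)=O(p^{3/2})$ of Theorem~\ref{thm:upper}, and use $(1-\varphi/2)(\varphi-1)=\varphi-3/2$.
\end{proof}

Here $1-\varphi/2=0.1909\ldots$ and $\varphi-3/2=0.1180\ldots$. We note three consequences of our results.
\begin{enumerate}
\item For fixed $r$, the ratio $s_r(p)/s(p)$ grows at least as fast as a constant times $p^{0.118}$. It still grows as a power of $p$ when $r\le p^{0.19}$. This answers the question of Section 1.
\item For fixed $r\ge3$, Theorem~\ref{thm:lower} and Euler extrapolation give
\[
\frac{p^{\varphi}}{600\,r^{\varphi-1}}\ \le\ s_r(p)\ \le\ \frac{p(p+1)}2 .
\]
\item Proposition~\ref{prop:curve} does not use storage, and for the block of all stages it holds with $r=0$. So a method of order $p\ge2$ with no $u$-accurate stage at a nonzero abscissa has $s\ge(p-2)^2/(16u)$. Euler extrapolation is such a method for $u=2$, and it is therefore optimal in that class up to a constant factor.
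\end{enumerate}

These statements concern growth in $p$. We have not tried to optimize the constants, and at the orders used in practice neither Theorem~\ref{thm:lower} nor Theorem~\ref{thm:upper} improves on the known counts. We make no claim about the stability of the methods of Section 5.

\ssection{FUTURE WORK}

We have not determined the exponent of $s_r(p)$ for fixed $r$, and we suspect that it is $2$ when $r\ge3$. The loss in our proof can be located. Proposition~\ref{prop:blocks} charges only for accurate stages at distinct abscissae, while Proposition~\ref{prop:curve} pays for every stage below the chosen accuracy, including fairly accurate ones that repeat an abscissa. Can repeated abscissae really shorten a low-storage method? For two registers, extrapolation in the form above is not available, and the growth may be faster. It would also be useful to know the least storage with which $O(p^{3/2})$ stages are possible. Finally, our proof uses the order conditions for nonlinear systems, and we do not know whether the bound persists for linear or for scalar equations.

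\ssection{CONCLUSIONS}

We have measured the storage of an RK method by the ranks of the blocks below the diagonal of its coefficient matrix, which treats all low-storage formats together. With storage rank $r$, order $p$ requires at least $p^{\varphi}/(600\,r^{\varphi-1})$ stages, for explicit and diagonally implicit methods alike. Without a limit on storage, $O(p^{3/2})$ stages are enough. So no format with a fixed number of registers can stay within a constant factor of the shortest explicit methods as the order grows.

\section*{\centering\normalfont\scshape REFERENCES}
\small
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=1pt}
\item Blanes, S., and Escorihuela-Tom\`as, A. (2026), ``D-splitting methods: 2N-storage embedded explicit pseudo-geometric Runge--Kutta methods using splitting methods,'' arXiv:2604.03457.
\item Brent, R. P., and Kung, H. T. (1978), ``Fast algorithms for manipulating formal power series,'' \emph{J. ACM}, 25, 581--595.
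\item Butcher, J. C. (1963), ``Coefficients for the study of Runge--Kutta integration processes,'' \emph{J. Austral. Math. Soc.}, 3, 185--201.
\item Butcher, J. C. (1965), ``On the attainable order of Runge--Kutta methods,'' \emph{Math. Comp.}, 19, 408--417.
\item Butcher, J. C. (1975), ``An order bound for Runge--Kutta methods,'' \emph{SIAM J. Numer. Anal.}, 12, 304--315.
\item Butcher, J. C. (1985), ``The non-existence of ten stage eighth order explicit Runge--Kutta methods,'' \emph{BIT}, 25, 521--540.
\item Carlini, E., Catalisano, M. V., and Geramita, A. V. (2012), ``The solution to the Waring problem for monomials and the sum of coprime monomials,'' \emph{J. Algebra}, 370, 5--14.
\item Carpenter, M. H., and Kennedy, C. A. (1994), ``Fourth-order 2N-storage Runge--Kutta schemes,'' NASA TM-109112.
\item Gill, S. (1951), ``A process for the step-by-step integration of differential equations in an automatic digital computing machine,'' \emph{Proc. Cambridge Philos. Soc.}, 47, 96--108.
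\item Gragg, W. B. (1965), ``On extrapolation algorithms for ordinary initial value problems,'' \emph{SIAM J. Numer. Anal.}, 2, 384--403.
\item Hairer, E., N{\o}rsett, S. P., and Wanner, G. (1993), \emph{Solving Ordinary Differential Equations I} (2nd ed.), Springer.
\item He, J., and Huang, J. (2026), ``Low stage and high order explicit Runge--Kutta methods via $Q$- and $D$-conditions: several construction details,'' arXiv:2605.16995.
\item Kennedy, C. A., Carpenter, M. H., and Lewis, R. M. (2000), ``Low-storage, explicit Runge--Kutta schemes for the compressible Navier--Stokes equations,'' \emph{Appl. Numer. Math.}, 35, 177--219.
\item Ketcheson, D. I. (2010), ``Runge--Kutta methods with minimum storage implementations,'' \emph{J. Comput. Phys.}, 229, 1763--1773.
\item Ranestad, K., and Schreyer, F.-O. (2011), ``On the rank of a symmetric form,'' \emph{J. Algebra}, 346, 340--342.
\item Stetter, H. J. (1978), ``The defect correction principle and discretization methods,'' \emph{Numer. Math.}, 29, 425--443.
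\item van der Houwen, P. J. (1972), ``Explicit Runge--Kutta formulas with increased stability boundaries,'' \emph{Numer. Math.}, 20, 149--164.
\item Williamson, J. H. (1980), ``Low-storage Runge--Kutta schemes,'' \emph{J. Comput. Phys.}, 35, 48--56.
\end{list}

\end{document}
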